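\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\R{{\mathbb{R}}}
\def\F{{\mathbb{F}}}
\def\cP{{\mathcal{P}}}
\def\cD{{\mathcal{D}}}
\def\cG{{\mathcal{G}}}
\def\cE{{\mathcal{E}}}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\aug}{aug}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\adj}{adj}

\newtheorem{example}{Example}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Regular completions of finitely generated $\Lambda$-free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lambda$ be an arbitrary ordered abelian group. We prove that every free $\Lambda$-valued Lyndon length function on an $n$-generated group $G$ extends to a regular free length function on $G \ast F_k$ for some $k \leqslant 2n-1$, and that this bound is optimal. The proof bounds the number of orbits of branch points and the rank of the group of lengths. It follows that every finitely generated $\Lambda$-free group is $\R^m$-free for some $m$, and hence finitely presented. We also construct a finitely presented $\R^2$-free group which is not $\Z^m$-free for any $m$, disproving a conjecture of Kharlampovich, Myasnikov and Serbin.
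\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{se:intro}

Let $\Lambda$ be an ordered abelian group. A group is {\em $\Lambda$-free} if it acts freely and without inversions on a $\Lambda$-tree or, equivalently, carries a free Lyndon length function with values in $\Lambda$. For $\Lambda = \Z$ these are the free groups \cite{Lyndon}. Alperin and Bass \cite{AB} asked for a description of $\Lambda$-free groups in general. For finitely generated groups and $\Lambda = \R$ the answer is Rips' theorem \cite{GLP, BF}. Bass \cite{Bass} treated $\Lambda = \Lambda_0 \oplus \Z$, and Guirardel \cite{Guirardel} described finitely generated $\R^n$-free groups, showing in particular that they are finitely presented. For arbitrary $\Lambda$, Kharlampovich, Myasnikov and Serbin \cite{KMS1} described the finitely {\em presented} $\Lambda$-free groups and showed that they are $\R^n$-free. The finitely {\em generated} case was left open; see the surveys \cite{KMS3, KV}.

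\smallskip

The combinatorial approach to these groups works best for {\em regular} actions, in which all branch points lie in the orbit of the base point. A {\em regular completion} of a $\Lambda$-free group $G$ is a group $H \supseteq G$ with a regular free length function in $\Lambda$ which extends that of $G$. Chiswell and M\"uller \cite{CM} showed that a regular completion always exists, but theirs is in general infinitely generated. The authors of \cite{KMS2} asked whether a finitely generated $\Lambda$-free group always has a finitely generated one. A positive answer was known in two cases:
\begin{itemize}
\item $\Lambda = \Z^n$, which is the main theorem of \cite{KMS2};
\item $G$ is finitely presented \cite[Theorem 4]{KMS1}.
\end{itemize}
We answer the question in full, and we identify the completion. Write $b(G) = \dim H_1(G; \F_2)$, so that $b(G) \leqslant n$ if $G$ is $n$-generated.

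\smallskip

{\bf Theorem \ref{th:completion}.} {\em Let $G \neq 1$ be a finitely generated group with a free Lyndon length function $l : G \to \Lambda$, where $\Lambda$ is arbitrary. Then $l$ extends to a regular free length function $H \to \Lambda$, where $H = G \ast F_k$ for some $k \leqslant 2b(G) - 1$. The group $H$ is finitely presented. If $\Lambda$ is discretely ordered, then $H$ has a length-preserving embedding into $CDR(\Lambda, Y)$ for an alphabet $Y$ with at most $3b(G) - 1$ letters.}

\smallskip

Thus an $n$-generated group has a regular completion with $3n - 1$ generators. This is optimal for every $n$ (Example \ref{ex:sharp}). The main step is Theorem \ref{th:index}: there are at most $2b(G) - 1$ orbits of branch points, and the lengths lie in a subgroup of $\Lambda$ of rank at most $3b(G) - 1$. Together with Guirardel's theorem, this settles the finitely generated case of the Alperin--Bass problem in the following form.

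\smallskip

{\bf Theorem \ref{th:fp}.} {\em Every finitely generated $\Lambda$-free group $G \neq 1$ is $\R^{m}$-free with $m = 3b(G) - 1$. In particular, it is finitely presented.}

\smallskip

One would like to replace $\R^m$ by $\Z^m$ here, so that the theory of $\Z^m$-free groups would cover all cases. For finitely presented groups this is \cite[Conjecture 1]{KMS1}. It is false.

\smallskip

{\bf Theorem \ref{th:example}.} {\em There is a finitely presented $\R^2$-free group which is not $\Z^n$-free for any $n$.}

\smallskip

For free groups acting on $\R$-trees, bounds of the kind in Theorem \ref{th:index} are due to Jiang \cite{Jiang} and to Gaboriau and Levitt \cite{GL}. See \cite{Fioravanti} for finiteness of branching for finitely presented groups acting on $\R$-trees. From \cite{GL} we take two ideas: counting directions along the leaves of a finite system of isometries, and reducing lengths modulo $2$. When the group is not free, the leaves contain cycles and the count of \cite{GL} breaks down. Over $\R$ such cycles can be removed by a theorem of Gaboriau \cite{Gaboriau}, whose proof uses Lebesgue measure. We keep the cycles and control them by an elementary lemma on matrices over $\F_2[\Lambda]$. The Rips machine enters only through Guirardel's theorem, and the results of \cite{KMS1, KMS2} are not used.

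The main theorem of \cite{KMS2} also has an algorithmic part, for $\Z^n$-free groups with an effective hierarchy. We do not extend that part: our construction is explicit once the orbits of branch points are known, but we give no algorithm for finding them.

\section{Preliminaries}
\label{se:prelim}

Our reference for $\Lambda$-trees and length functions is \cite{Chiswell}. The groups $\Z^n$, $\Q^n$, $\R^n$ carry the right lexicographic order. The {\em rank} of $\Lambda$ is the dimension of $\Lambda \otimes \Q$. By Hahn's theorem, an ordered abelian group of rank at most $m$ embeds in $\R^m$.

\subsection{$\Lambda$-trees}
\label{subs:trees}

Let $(T, d)$ be a $\Lambda$-tree. We write $\med(x, y, z)$ for the common point of $[x,y]$, $[y,z]$ and $[x,z]$. It is one of $x, y, z$ or a branch point, in the following sense. Points $y, y' \neq x$ lie in the same {\em direction} at $x$ if $[x, y] \cap [x, y'] \neq \{x\}$. The {\em valence} $\val(x) = \val_T(x)$ is the number of directions at $x$, and $x$ is a {\em branch point} if $\val(x) \geqslant 3$. A {\em germ} of $T$ is a point together with a direction at it.

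The subtree {\em spanned} by a set $A$ is the union of the segments with endpoints in $A$. In this subtree every direction meets $A$, and points outside $A$ have valence at least $2$. Suppose that $K$ is spanned by a finite set $A$ with at least two points. We call the points of $A$ and the branch points of $K$ the {\em nodes} of $K$. They cut $K$ into finitely many non-degenerate segments, the {\em arcs}, which form a finite combinatorial tree. Hence
\begin{equation}
\label{eq:nodes}
\sum_{x \text{ a node}} (\val_K(x) - 2) = -2.
\end{equation}

An isometry $g$ is hyperbolic if and only if $d(x, g^2 x) > d(x, g x)$ for one, and then every, point $x$. It then has an axis and a translation length $\ell(g) > 0$. We call an action {\em free} if every non-trivial element is hyperbolic, so inversions are excluded. In Section \ref{se:example} we use two standard facts (see \cite[Chapter 3]{Chiswell}).
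\begin{enumerate}
\item[(A1)] Suppose that none of $g_1, \ldots, g_k$ fixes $x$. Then $\ell(g_1 \cdots g_k) \leqslant \sum_i d(x, g_i x)$. Equality holds if and only if $g_i^{-1} x$ and $g_{i+1} x$ lie in different directions at $x$ for every $i$ modulo $k$.
\item[(A2)] Let $u, v$ be hyperbolic. If their axes share more than one point, then $\ell(uv) \neq \ell(uv^{-1})$. Otherwise let $\delta$ be the distance between the axes. Then, for non-zero exponents,
$$\ell(u^{i_1} v^{j_1} \cdots u^{i_k} v^{j_k}) = \sum_r \big( |i_r| \ell(u) + |j_r| \ell(v) \big) + 2k\delta.$$
\end{enumerate}

\subsection{Length functions and infinite words}
\label{subs:length}

For a function $l : G \to \Lambda$ put $c(g, h) = \frac12 (l(g) + l(h) - l(g^{-1} h))$. We call $l$ a {\em free Lyndon length function} if for all $f, g, h \in G$
\begin{enumerate}
\item[(L1)] $l(1) = 0$ and $l(g) = l(g^{-1}) \geqslant 0$,
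\item[(L2)] $c(g,h) \in \Lambda$ and $c(g, h) \geqslant \min\{c(g, f), c(f, h)\}$,
\item[(L3)] $l(g^2) > l(g)$ whenever $g \neq 1$.
\end{enumerate}
These are exactly the functions $l(g) = d(x_0, g x_0)$ given by a free action on a $\Lambda$-tree $T$ with a base point $x_0$ \cite[Theorem 2.4.6]{Chiswell}. We may assume that $T$ is spanned by $G x_0$. The function $l$ is {\em regular} if $\med(x_0, g x_0, h x_0) \in G x_0$ for all $g, h \in G$. The distance from $x_0$ to this median is $c(g,h)$. The {\em group of lengths} $\Lambda(l)$ is the subgroup of $\Lambda$ generated by all $c(g, h)$. It contains $l(g) = c(g,g)$.

Let $\Lambda$ have a least positive element $1$, and let $Y$ be an alphabet. A {\em $\Lambda$-word} of length $\lambda$ is a map $[1, \lambda] \to Y^{\pm 1}$. It is {\em reduced} if no two consecutive letters are mutually inverse. The product $v \ast w$ of reduced words is defined when $v^{-1}$ and $w$ have a longest common initial segment, and is obtained by cancelling that segment. The set $CDR(\Lambda, Y)$ consists of the reduced words $p w p^{-1}$ with $w$ cyclically reduced. On any group contained in $CDR(\Lambda, Y)$, word length is a free Lyndon length function \cite{MRS}.

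\begin{theorem} \cite[Section 7]{Guirardel}
\label{th:guirardel}
A finitely generated $\R^m$-free group can be built from finitely generated free abelian groups and surface groups by finitely many free products and splittings over cyclic subgroups. It is finitely presented, it has a finite classifying space, and its abelian subgroups are finitely generated.
\end{theorem}

\subsection{Gluing trees along points}
\label{subs:gluing}

The next lemma is an instance of the standard construction of a graph of actions (see \cite[Section 4]{Guirardel}).

\begin{lemma}
\label{le:glue}
For $1 \leqslant i \leqslant m$, let $G_i$ act freely on a $\Lambda$-tree $T_i$, and let $P_i \subseteq T_i$ be a finite non-empty set of points in distinct orbits. Put $k = \sum_i (|P_i| - 1)$. Then $H = G_1 \ast \cdots \ast G_m \ast F_k$ acts freely on a $\Lambda$-tree which contains each $T_i$ equivariantly and is covered by their translates. All points of the sets $P_i$ lie in one $H$-orbit, and have valence $\sum_i \sum_{p \in P_i} \val_{T_i}(p)$. Any point outside this orbit lies in just one translate, and has the same valence as in that translate.
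\end{lemma}
\begin{proof}
Form a graph of groups with a central vertex carrying the trivial group and with vertices carrying $G_1, \ldots, G_m$. Join $G_i$ to the center by one edge, with trivial group, for each point of $P_i$. The fundamental group is $H$. In the Bass--Serre tree, the edges at a vertex of type $G_i$ correspond bijectively to the points of $G_i P_i$. Replace each such vertex by a copy of $T_i$, and identify points whose edges lead to the same central vertex.

The copies are glued at points in the pattern of a tree, so the result is a $\Lambda$-tree with the stated valences. The gluing points form one $H$-orbit with trivial stabilizers. The stabilizer of any other point preserves the copy containing it, and so is trivial too. There are no inversions, because $H$ is torsion-free.
\end{proof}

\section{Branch points and the group of lengths}
\label{se:index}

All vector spaces in this section are over $\F_2$.

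\subsection{A lemma on polynomials}
\label{subs:poly}

Let $R = \F_2[\Lambda]$, whose elements we write as finite sums of monomials $t^\lambda$, $\lambda \in \Lambda$. For $f \in R$, let $\aug(f) \in \F_2$ be the sum of the coefficients and $\ct(f) \in \F_2$ the coefficient of $t^0$. We apply both maps entrywise to vectors and matrices.

\begin{lemma}
\label{le:poly}
Let $M$ be a submodule of $R^N$, and let $\lambda_1, \ldots, \lambda_N \in \Lambda$ be positive. Let $W$ be the space of all $f \in M$ such that, for each $i$, the exponents of $f_i$ lie in $[0, \lambda_i)$. Then $\dim \aug(W) \leqslant \dim \ct(W)$.
\end{lemma}
\begin{proof}
Let $\rho = \dim \aug(W)$, which we may assume positive. Choose a $\rho \times N$ matrix $B$ with rows in $W$ such that $\aug(B)$ has rank $\rho$. Since $\aug$ is a ring homomorphism, $B$ has a non-zero $\rho \times \rho$ minor. Let $\delta$ be the least exponent which occurs in any $\rho \times \rho$ minor of $B$. Suppose it occurs in $\det A$, where $A$ is a submatrix of $B$, and put $C = t^{-\delta} \adj(A)$.

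By Cramer's rule, each entry of $\adj(A) B$ is zero or a $\rho \times \rho$ minor of $B$. So all exponents in $CB$ are non-negative. Also, $CB$ has the submatrix $t^{-\delta} \det(A) I$, so $\ct(CB)$ has rank $\rho$.

Write $C = C' + C''$, where $C'$ collects the monomials with exponent $\leqslant 0$ and $C''$ those with exponent $> 0$. All exponents in $C'' B$ are positive. Hence all exponents in $C' B = CB - C''B$ are non-negative, and $\ct(C'B) = \ct(CB)$. The exponents in the $i$-th column of $C'B$ are less than $\lambda_i$, because this holds for $B$ and $C'$ has no positive exponents. The rows of $C'B$ lie in $M$, and therefore in $W$. Thus $\dim \ct(W) \geqslant \rho$.
\end{proof}

\subsection{Systems of bands}
\label{subs:bands}

Let $G$ act freely on a $\Lambda$-tree $T$, and let $K \subseteq T$ be spanned by a finite set with at least two points. A {\em band} is a pair $(g, I)$, where $g \in G$ and $I$ is a non-degenerate segment such that each of $I$ and $gI$ lies in an arc of $K$. Fix bands $(g_j, I_j)$, $1 \leqslant j \leqslant J$, and define two graphs.
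\begin{itemize}
\item The vertices of $\cP$ are the points of $K$. For each $j$ and each $x \in I_j$, an edge $(j, x)$ joins $x$ to $g_j x$.
\item The vertices of $\cD$ are the germs of $K$. For each $j$ and each germ $\xi$ of $I_j$, an edge $(j, \xi)$ joins $\xi$ to $g_j \xi$.
\end{itemize}
Forgetting directions gives a map of graphs $\pi : \cD \to \cP$. The components of $\cP$ are called {\em leaves}. For a leaf $O$, let $\val(O)$ be the number of components of $\cD$ over $O$.

A path in $\cD$ between two germs at $x$ gives an element of $G$ which fixes $x$ and carries one germ to the other. This element is trivial. Hence distinct germs at one point lie in distinct components of $\cD$, and
\begin{equation}
\label{eq:val}
\val(O) \geqslant \val_K(x) \quad \text{for every } x \in O.
\end{equation}

For a graph $\mathcal{X}$, let $Z(\mathcal{X})$ be its space of finite $1$-cycles. Define $\theta : Z(\cP) \to \F_2^J$ by counting the edges of a cycle in each band, and put
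$$\kappa = J - \dim \theta(Z(\cP)).$$

\begin{lemma}
\label{le:count}
If a leaf $O$ contains no node and no endpoint of any $I_j$, then $\val(O) = 2$. Moreover,
$$\sum_O (\val(O) - 2) \leqslant 2\kappa - 2.$$
\end{lemma}
\begin{proof}
{\bf Step 1}. {\em Counting components.} Call the edge $(j, x)$ {\em singular} if $x$ is an endpoint of $I_j$. There are $2J$ singular edges, and exactly one edge of $\cD$ lies over each of them. We call these edges of $\cD$ singular as well. Let $\cP^\circ$ and $\cD^\circ$ be the graphs obtained by deleting the singular edges, and put
$$\sigma = \dim Z(\cP) / Z(\cP^\circ), \qquad \mu = \dim Z(\cD) / Z(\cD^\circ).$$

A node $x$ is isolated in $\cP^\circ$, and $\val_K(x)$ isolated vertices of $\cD^\circ$ lie over it. Over every other component of $\cP^\circ$, the map $\pi : \cD^\circ \to \cP^\circ$ is a two-sheeted covering. This covering is trivial, since the two germs at a point are in different components. This proves the first assertion.

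Now restrict all four graphs to the leaves which contain a node or a singular edge. They then have finitely many components, and we denote their number by $\#$. By (\ref{eq:nodes}), $\#\cD^\circ - 2\, \#\cP^\circ = -2$. Putting the singular edges back gives $\#\cP = \#\cP^\circ - 2J + \sigma$ and $\#\cD = \#\cD^\circ - 2J + \mu$. Hence
\begin{equation}
\label{eq:sum}
\sum_O (\val(O) - 2) = \#\cD - 2\, \#\cP = 2J + \mu - 2\sigma - 2.
\end{equation}

\smallskip

{\bf Step 2}. {\em We claim that $\dim \theta \pi (Z(\cD)) \leqslant \mu / 2$.} Each $I_j$ has two orientations, which gives $2J$ oriented bands. For an oriented band $i$, let $\lambda_i$ be its length and $\bar{i}$ its reverse. Denote by $(i, p)$, for $p \in [0, \lambda_i)$, the edge of $\cD$ given by the forward germ at distance $p$ from the initial point. Every edge of $\cD$ has exactly one such name, and the singular edges are the $(i, 0)$. In the same way, name the vertices of $\cD$ as $(e, p)$, where $e$ is an oriented arc of length $|e|$ and $p \in [0, |e|)$.

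The edge $(i, p)$ joins $(e, a + p)$ to $(e', a' + p)$, where $e, e', a, a'$ depend only on $i$. Represent $(i, p)$ by the vector in $R^{2J}$ with $t^p$ in position $i$ and zeros elsewhere, and represent vertices similarly. Then the boundary map of $\cD$ is the restriction of an $R$-linear map. So $Z(\cD)$ is a space $W$ as in Lemma \ref{le:poly}, with $M$ the kernel of this map. The vector $\ct(f)$ lists the singular edges of $f$, so $\dim \ct(W) = \mu$. By Lemma \ref{le:poly}, the space $U = \aug(W) \subseteq \F_2^{2J}$ has dimension at most $\mu$.

Let $\iota$ be the involution of $\F_2^{2J}$ which exchanges the coordinates $i$ and $\bar{i}$ for all $i$. Then $\iota U = U$. Indeed, given $f \in W$, choose $\eta > 0$ such that $p + \eta \leqslant \lambda_i$ for all edges $(i, p)$ of $f$. Move each germ forward by $\eta$ and reverse it. This replaces the edges $(i, p)$ of $f$ by $(\bar{i}, \lambda_i - p - \eta)$ and their endpoints $(e, q)$ by $(\bar{e}, |e| - q - \eta)$, preserving incidence. The result is a cycle $f'$ with $\aug(f') = \iota \aug(f)$.

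The $j$-th coordinate of $\theta\pi(f)$ is the sum of the coordinates of $\aug(f)$ for the two orientations of $I_j$. Hence $\theta\pi(W) \cong (1 + \iota) U$. Over $\F_2$ the endomorphism $1 + \iota$ of $U$ has square zero, so its rank is at most $\frac12 \dim U$. The claim follows.

\smallskip

{\bf Step 3}. The map $\pi$ sends $Z(\cD^\circ)$ onto $Z(\cP^\circ)$, because the covering in Step 1 is trivial. It is bijective on singular edges, so it embeds $Z(\cD)/Z(\cD^\circ)$ into $Z(\cP)/Z(\cP^\circ)$. Thus $\pi(Z(\cD))$ has codimension $\sigma - \mu$ in $Z(\cP)$. By Step 2,
$$J - \kappa = \dim \theta(Z(\cP)) \leqslant \mu/2 + (\sigma - \mu).$$
So $2J + \mu - 2\sigma \leqslant 2\kappa$, and (\ref{eq:sum}) completes the proof.
\end{proof}

\subsection{Finitely generated groups}
\label{subs:fg}

We now apply Lemma \ref{le:count} to finite subtrees which exhaust $T$.

\begin{theorem}
\label{th:index}
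Let a finitely generated group $G \neq 1$ act freely on a $\Lambda$-tree $T$ spanned by an orbit $G x_0$. Put $l(g) = d(x_0, g x_0)$ and $b = b(G)$. Then
\begin{enumerate}
\item[(a)] $\sum (\val(x) - 2) \leqslant 2b - 2$, where $x$ runs over representatives of the orbits in $T$. In particular, there are at most $2b - 1$ orbits of branch points.
\item[(b)] $\Lambda(l)$ has rank at most $3b - \val(x_0) \leqslant 3b - 1$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $S$ be a finite symmetric generating set with $1 \notin S$. Let $B_r$ be the ball of radius $r$ in the word metric, and let $K_r$ be spanned by $B_r x_0$. The kernel of $\F_2^S \to H_1(G; \F_2)$ is spanned by the vectors $s_1 + \cdots + s_m$ with $s_m \cdots s_1 = 1$. Take $r \geqslant 2$ so large that the relations with $m \leqslant r$ suffice. Call these the {\em short} relations, and put $K = K_r$.

For $s \in S$ we have $s K_{r-1} \subseteq K$. Cut $K_{r-1}$ into segments $I$ at the nodes of $K$ and at their images under $s^{-1}$. We use all the resulting bands $(s, I)$, for all $s \in S$. Then $x$ is adjacent to $sx$ in $\cP$ whenever $x \in K_{r-1}$ and $s \in S$. In particular, $B_r x_0$ lies in one leaf $O_0$. By (\ref{eq:val}), every other leaf $O$ has $\val(O) \geqslant 2$.

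Two bands with the same $s$ and a common endpoint give a cycle of length $2$ in $\cP$. As $K_{r-1}$ is a tree, all bands with the same $s$ have the same image in $\F_2^J / \theta(Z(\cP))$. These images satisfy the short relations, because a short relation gives a closed path $x_0, s_1 x_0, s_2 s_1 x_0, \ldots$ in $\cP$. Hence $\kappa \leqslant b$, and Lemma \ref{le:count} gives
\begin{equation}
\label{eq:leaves}
\sum_O (\val(O) - 2) \leqslant 2b - 2.
\end{equation}

\smallskip

(a) Take points $x_0, \ldots, x_k$ in distinct orbits, and a finite set $D_i$ of directions at each $x_i$. For large $r$, the tree $K$ contains these points and meets these directions. The points lie in distinct leaves, so $\sum_i (|D_i| - 2) \leqslant 2b - 2$ by (\ref{eq:val}) and (\ref{eq:leaves}). Since $\val(x_0) \geqslant 1$ and all points outside $G x_0$ have valence at least $2$, (a) follows.

\smallskip

(b) By (a), $\val(x_0)$ is finite, so we may assume that $\val_K(x_0) = \val(x_0)$. Let $O_1, \ldots, O_k$ be the leaves other than $O_0$ with $\val(O_i) \geqslant 3$. By (\ref{eq:leaves}), $k \leqslant 2b - \val(x_0)$. The set $\Sigma = O_0 \cup \cdots \cup O_k$ contains all nodes of $K$. Let $L \leqslant \Lambda$ be generated by the distances $d(x_0, x)$ with $x \in \Sigma$. Any finitely many of the elements $c(g,h)$ lie in $L$ once $r$ is large. So it is enough to show that $L$ has rank at most $b + k$. We use the identity
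\begin{equation}
\label{eq:median}
d(x, y) = d(x_0, x) + d(x_0, y) - 2 d(x_0, \med(x_0, x, y)).
\end{equation}

First, $L$ is finitely generated. Let $P$ be the finite set of all nodes and all endpoints of the segments $I_j$ and $g_j I_j$. Let $L_P$ be generated by the distances $d(x_0, p)$ with $p \in P$. For $x \in K$ and $p \in P$, the point $\med(x_0, x, p)$ is $x$ or lies in $P$. So (\ref{eq:median}) gives $d(x, p) \equiv \pm d(x_0, x) \pmod{L_P}$. If $x \in I_j$ and $p$ is an endpoint of $I_j$, then $d(x, p) = d(g_j x, g_j p)$. Hence $d(x_0, x)$ is constant along each leaf, modulo $L_P$ and up to sign. Each $O_i$ meets $P$, by the first part of Lemma \ref{le:count}. Thus $L \leqslant L_P$.

It follows that $L$ is free abelian of rank $\dim L / 2L$. The space $L/2L$ is spanned by the classes $\varphi(x) = d(x_0, x) + 2L$ with $x \in \Sigma$. For $x, y \in \Sigma$ we have $\med(x_0, x, y) \in \Sigma$, so the class of $d(x, y)$ is $\varphi(x) + \varphi(y)$ by (\ref{eq:median}). The equality $d(s x_0, s x) = d(x_0, x)$ now gives
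$$\varphi(s x) = \varphi(x) + \varphi(s x_0) \qquad (s \in S,\ x \in \Sigma \cap K_{r-1}).$$
Hence $L/2L$ is spanned by the classes $\varphi(s x_0)$, $s \in S$, together with one value of $\varphi$ on each of $O_1, \ldots, O_k$. By the same formula, the classes $\varphi(s x_0)$ satisfy the short relations, so they span a space of dimension at most $b$. Thus $\dim L/2L \leqslant b + k$.
\end{proof}

The group $\Lambda(l)$ need not be finitely generated, even for a free action of $F_3$ on an $\R$-tree \cite{GL}.

\begin{theorem}
\label{th:fp}
Every finitely generated $\Lambda$-free group $G \neq 1$ is $\R^{m}$-free with $m = 3b(G) - 1$. In particular, it is finitely presented.
\end{theorem}
\begin{proof}
Let $l$ be a free Lyndon length function on $G$. By Theorem \ref{th:index}(b), there is an embedding of ordered groups $\Lambda(l) \to \R^m$. Its composition with $l$ satisfies (L1)--(L3), so $G$ is $\R^m$-free. Now apply Theorem \ref{th:guirardel}.
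\end{proof}

The other conclusions of Theorem \ref{th:guirardel} hold for $G$ as well, and so do the consequences of $\R^m$-freeness collected in \cite{KMS3}. For example, $G$ is hyperbolic relative to its maximal non-cyclic abelian subgroups \cite{Dahmani}, and is therefore biautomatic \cite{Rebbechi}. This answers Problem (GA2) of \cite{BMS}.

\section{Regular completions}
\label{se:completion}

Since there are only finitely many orbits of branch points, we can glue them all to the orbit of the base point.

\begin{theorem}
\label{th:completion}
Let $G \neq 1$ be a finitely generated group with a free Lyndon length function $l : G \to \Lambda$, where $\Lambda$ is arbitrary. Then $l$ extends to a regular free length function $H \to \Lambda$, where $H = G \ast F_k$ for some $k \leqslant 2b(G) - 1$. The group $H$ is finitely presented. If $\Lambda$ is discretely ordered, then $H$ has a length-preserving embedding into $CDR(\Lambda, Y)$ for an alphabet $Y$ with at most $3b(G) - 1$ letters.
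\end{theorem}
\begin{proof}
Let $T$ and $x_0$ be as in Subsection \ref{subs:length}, and put $b = b(G)$. Let $x_1, \ldots, x_k$ represent the orbits of branch points outside $G x_0$. By Theorem \ref{th:index}(a), $k \leqslant 2b - 1$. Apply Lemma \ref{le:glue} to $T$ and $\{x_0, \ldots, x_k\}$. We obtain a free action of $H = G \ast F_k$ on a $\Lambda$-tree $T' \supseteq T$ in which every point outside $H x_0$ has valence $2$. The function $h \mapsto d(x_0, h x_0)$ is therefore free and regular, and it extends $l$. By Theorem \ref{th:fp}, $H$ is finitely presented. The valence of $x_0$ in $T'$ is
$$D = \sum_{i=0}^k \val_T(x_i) \leqslant (2b - 2) + 2(k + 1) \leqslant 6b - 2.$$

Now let $\Lambda$ be discretely ordered. Join the points of $T'$ at distance $1$ by edges. The group $H$ acts on this graph freely and without inversions. In the quotient graph the image of $x_0$ has degree $D$, and all other vertices have degree $2$. So the component of this image is a union of cycles and rays which meet only there. Pair the rays into lines, leaving at most one unpaired. This divides the component into $\lceil D/2 \rceil \leqslant 3b - 1$ pieces. Orient each piece coherently and label its edges by a letter of its own. Let $Y$ be the set of these letters. Each remaining component is a cycle or a line, which we orient coherently and label by any one letter of $Y$. Reversed edges receive inverse labels.

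This labeling lifts to an $H$-invariant labeling of $T'$ in which edges with a common origin have different labels. Let $w_h$ be the $\Lambda$-word read along $[x_0, h x_0]$. It is reduced, it has length $d(x_0, h x_0)$, and $w_{h^{-1}} = w_h^{-1}$. The longest common initial segment of $w_g$ and $w_h$ exists and is the label of $[x_0, g x_0] \cap [x_0, h x_0]$. Hence $w_g \ast w_h = w_{gh}$. If $h \neq 1$ and $q$ is the projection of $x_0$ to the axis of $h$, then $[x_0, h x_0] = [x_0, q] \cup [q, hq] \cup [hq, h x_0]$. This shows that $w_h \in CDR(\Lambda, Y)$. So $h \mapsto w_h$ is the required embedding.
\end{proof}

\begin{example}
\label{ex:sharp}
For every $n \geqslant 1$, the group $F_n$ has a free length function in $\Lambda = \Z^{3n-1}$ such that every regular completion needs at least $3n - 1$ generators.
\end{example}
\begin{proof}
Take a finite connected graph of rank $n$ with one vertex of degree $1$ and all others of degree $3$. It has $3n - 1$ edges, to which we assign the standard basis vectors of $\Lambda$ as lengths. The universal cover gives a free action of $F_n$ on a $\Lambda$-tree. Let $x_0$ be a lift of the vertex of degree $1$. Every vertex has the form $\med(x_0, g x_0, h x_0)$, so $\Lambda(l) = \Lambda$.

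Let $H$ be a regular completion. The map $h \mapsto l(h) + 2\Lambda$ is a homomorphism $H \to \Lambda / 2\Lambda$, because $l(gh) = l(g) + l(h) - 2c(g^{-1}, h)$. By regularity, every $c(g,h)$ is the length of an element of $H$. So $H$ maps onto $\Lambda/2\Lambda \cong \F_2^{3n-1}$.
\end{proof}

In this example, equality holds in both parts of Theorem \ref{th:index}.

\section{A group which is not $\Z^n$-free}
\label{se:example}

We first show that linear relations between lengths can be enforced by passing to a larger group. We then exhibit relations which can be satisfied over $\R$ but not over $\Q^n$.

\subsection{Prescribing relations between lengths}
\label{subs:force}

The first lemma is a special case of Bass' combination theorem \cite{Bass}. We include the argument. In a free action on an $\R$-tree, the stabilizer of either end of the axis of $a$ is the centralizer of $a$. Indeed, if $g$ fixes such an end, then the commutator $[g, a]$ fixes a ray.

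\begin{lemma}
\label{le:hnn}
Let $\Gamma$ act freely on an $\R$-tree $T$. For $1 \leqslant i \leqslant m$, let $a_i, a_i' \neq 1$ generate their own centralizers and satisfy $\ell(a_i) = \ell(a_i')$. Suppose that the attracting ends of the $a_i$ and the repelling ends of the $a_i'$ lie in $2m$ distinct orbits. Then $G = \langle \Gamma, t_1, \ldots, t_m \mid t_i a_i t_i^{-1} = a_i' \rangle$ is $\R^2$-free.
\end{lemma}
\begin{proof}
Put a copy of $T$ at each vertex of the Bass--Serre tree of $G$. The given ends assign to each oriented edge $e$, equivariantly, an end $\xi_e$ of the copy at its origin. Different edges at a vertex receive different ends. Choose Busemann functions $\beta_e$, decreasing towards $\xi_e$, so that the family of sums $\beta_e(p) + \beta_{\bar e}(p')$ is $G$-invariant. This is possible because a generator of an edge group moves points towards one of $\xi_e, \xi_{\bar e}$ and away from the other by the same amount.

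Fix a ray to each $\xi_e$. Given finitely many copies of $T$ forming a subtree of the Bass--Serre tree, and a large real number $M$, glue them by identifying the points of level $-M/2$ on the rays to $\xi_e$ and $\xi_{\bar e}$. The result is an $\R$-tree. If $p$ and $p'$ lie in copies which are $k$ edges apart, then for all large $M$ their distance is $D + kM$, where $D$ depends only on $p$ and $p'$. Put $d(p, p') = (D, k) \in \R^2$.

This defines a $G$-invariant metric on the disjoint union of the copies. It is $0$-hyperbolic, since the four-point inequality holds for all large $M$. So the union embeds equivariantly in an $\R^2$-tree \cite[Section 2.4]{Chiswell}. Every $g \neq 1$ satisfies $d(p, g^2 p) > d(p, gp)$ for some $p$. If $g$ preserves a copy of $T$, take $p$ in that copy. Otherwise compare the second coordinates.
\end{proof}

\begin{lemma}
\label{le:force}
Let a finitely presented group $\Gamma$ act freely on an $\R$-tree with base point $x_0$ and length function $l$. Let $\cE$ be a finite system of homogeneous linear equations with integer coefficients satisfied by the values $l(g)$, $g \in \Gamma$. Then $\Gamma$ embeds in a finitely presented $\R^2$-free group $G$ with the following property. For every free action of $G$ on any $\Lambda$-tree, there is a point $x'$ such that the values $l'(g) = d(x', g x')$ satisfy $\cE$.
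\end{lemma}
\begin{proof}
Write each equation as $l(g_1) + \cdots + l(g_p) = l(h_1) + \cdots + l(h_q)$ with all $g_i, h_j \neq 1$. By Lemma \ref{le:glue}, we can glue the Cayley tree of $F(u,v)$, with edges of length $1$, to the given tree at $x_0$. This gives a free action of $\Gamma' = \Gamma \ast F(u, v)$ on an $\R$-tree. By (A1), the following equalities hold in it:
\begin{enumerate}
\item[(i)] $\ell(u) = \ell(v)$, $\ \ell(uv) = \ell(uv^{-1})$ and $\ell(u^4 v) = \ell(u v^2 u v^{-1})$;
\item[(ii)] $\ell(gu) = \ell(gu^{-1}) = \ell(gv) = \ell(gv^{-1})$ for each $g$ which occurs in $\cE$;
\item[(iii)] $\ell(g_1 u g_2 u \cdots g_p u^{q+1} v) = \ell(h_1 u h_2 u \cdots h_q u^{p+1} v)$ for each equation.
\end{enumerate}

Each element in (i)--(iii) has exponent sum $\pm 1$ in $u$ or in $v$, and so generates its centralizer in $\Gamma'$. Choose one representative of these elements from each class under conjugation and inversion. The ends of the axes of the representatives lie in pairwise distinct orbits: ends of different representatives have non-conjugate stabilizers, and no element reverses an axis. For each value of $\ell$, list the representatives with this value as $w_1, w_2, \ldots$. Apply Lemma \ref{le:hnn} to all the pairs $(w_i, w_{i+1})$ from all the lists. We obtain a finitely presented $\R^2$-free group $G \supseteq \Gamma'$. In $G$, the two elements in each of the equalities (i)--(iii) are conjugate up to inversion. So these equalities hold in every action of $G$.

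Consider a free action of $G$ on a $\Lambda$-tree, and put $a = \ell(u) = \ell(v)$. By (i) and (A2), the axes of $u$ and $v$ share at most one point, and their distance $\delta$ satisfies $5a + 2\delta = 5a + 4\delta$. So they meet in exactly one point $x'$. The points $u^{\pm 1} x'$, $v^{\pm 1} x'$ lie in four distinct directions at $x'$.

Let $g$ occur in $\cE$ and let $w \in \{u^{\pm 1}, v^{\pm 1}\}$. By (A1), $\ell(gw) = l'(g) + a$ unless $w x'$ shares a direction with $g^{-1} x'$, or $w^{-1} x'$ shares a direction with $g x'$. This excludes at most two of the four choices of $w$, and for an excluded choice $\ell(gw)$ is smaller. By (ii), no choice is excluded. Thus $g^{\pm 1} x'$ lie in none of the four directions. Now (A1) turns (iii) into
$$\sum_i l'(g_i) + (p + q + 1) a = \sum_j l'(h_j) + (p + q + 1) a,$$
which is the required equation.
\end{proof}

\subsection{An interval exchange with flips}
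\label{subs:iet}

For positive $x, y, z \in \Lambda$ put
$$s = x + y + z, \qquad c_0 = 0, \quad c_1 = x + y, \quad c_2 = s + x, \quad c_3 = 2s.$$
We say that an action on a $\Lambda$-tree {\em realizes} the triple $(x, y, z)$ if there are an isometric embedding $\gamma$ of $[0, 4s]$ in the tree and group elements $g_0, g_1, g_2, g_3$ such that
\begin{align*}
g_0\, \gamma(p) &= \gamma(p + 2s) && \text{for } p \in [0, 2s], \\
g_i\, \gamma(p) &= \gamma(c_{i-1} + c_i + s - p) && \text{for } p \in [c_{i-1}, c_i],\ i = 1, 2, 3.
\end{align*}
For $\Lambda = \R$, the second formula defines a partial bijection $\tau$ of the circle $\R / 2s\Z$. It flips each of the three open arcs $(c_{i-1}, c_i)$ and then rotates the circle by a half-turn.

Let $\alpha$ be the real root of $\alpha + \alpha^2 + \alpha^3 = 1$. The next lemma is essentially known. The foliation in its proof comes from the example of Arnoux and Yoccoz \cite{AY}, and the induction is that of Arnoux and Rauzy \cite{AR}. See \cite{HP} for a study of the maps $\tau$. We give a direct proof.

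\begin{lemma}
\label{le:AY}
Some closed surface group has a free action on an $\R$-tree which realizes $(\alpha, \alpha^2, \alpha^3)$.
\end{lemma}
\begin{proof}
Foliate the annulus $(\R / 2s\Z) \times [0, 1]$ by vertical segments, and glue its top to its bottom by $\tau$. We obtain a measured foliation of a closed surface $N$, with a single singularity, which has six prongs. The leaf space of the lifted foliation of the universal cover is an $\R$-tree on which $\pi_1(N)$ acts. Transverse arcs embed in it isometrically, and the action is free if there are no closed leaves and no saddle connections (see \cite{MS}).

A lift of the core circle gives $\gamma$ and $g_0$. Following the leaves from $[c_{i-1}, c_i]$ once around the annulus leads to another lift of the core circle, and a suitable deck transformation carrying this lift back to the first is $g_i$. So the action realizes $(x, y, z)$. Closed leaves and saddle connections correspond to finite orbits of the partial bijection $\tau$, and it remains to exclude these.

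Modulo $s$, the three arcs become $(0, x + y)$, $(-z, x)$ and $(x, s)$, and $\tau$ becomes their reflections
$$r_1(p) = x + y - p, \qquad r_2(p) = x - z - p, \qquad r_3(p) = x + s - p.$$
Let $\cG(x, y, z)$ be the graph with vertex set $\R / s\Z$ and an edge from $p$ to $r_i(p)$ whenever $p$ is in the $i$-th arc. The three arcs are the complements of three closed gaps of lengths $z, y, x$ which tile the circle. So, up to isomorphism, the graph is unchanged by permuting or rescaling $x, y, z$. The neighbors of the residue of $p \in \R/2s\Z$ are the residues of those points $\tau^{\pm 1}(p)$ which are defined. Hence a finite orbit of $\tau$ gives a finite component of $\cG(x,y,z)$.

Suppose that $x > y + z$ and $y \neq z$. The reflection $r_1$ maps $[x, x + y)$ onto $(0, y]$, and $r_2$ maps $(x + y, s]$ onto $[x - z, x)$. Both maps are given by $p \mapsto x + y - p$ modulo $x$. Contract the corresponding edges and rename the vertex $x + y$ as $0$. The vertex set becomes $\R / x\Z$. The remaining edges of $r_1$, $r_2$, $r_3$ give the reflections of $(y, x)$, $(0, x - z)$, $(-z, y)$, respectively. So the new graph is isomorphic to $\cG(x - y - z, y, z)$.

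Every component contains a contracted edge. Indeed, a component without one avoids $[x, s] - \{x + y\}$. It also avoids $x + y$, whose neighbor $x + z$ lies in that set. So it lies in $(0, x)$ and is invariant under $r_1 r_2$, which is the translation by $y + z$. This is impossible. Therefore a finite component of $\cG(x,y,z)$ gives a strictly smaller one of $\cG(x - y - z, y, z)$.

For $(x, y, z) = (\alpha, \alpha^2, \alpha^3)$ the new triple is $\alpha \cdot (\alpha^3, \alpha, \alpha^2)$, so the two graphs are isomorphic. Hence there is no finite component.
\end{proof}

For positive $\varepsilon \in \Q^n$, we write $o(\varepsilon)$ for any element $\lambda$ such that $m |\lambda| < \varepsilon$ for all integers $m$, and for any triple of such elements.

\begin{lemma}
\label{le:odd}
Let $X, Y, Z$ be odd positive integers, and let $\varepsilon \in \Q^n$ be positive. No free action on a $\Q^n$-tree realizes a triple of the form $\varepsilon (X, Y, Z) + o(\varepsilon)$.
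\end{lemma}
\begin{proof}
Consider the map $\tau$ for the integer triple $(X, Y, Z)$, and denote its parameters by $S$ and $C_i$. Then $S$ is odd and all the $C_i$ are even. The map $\tau$ flips the unit interval $(k, k + 1) \subseteq (C_{i-1}, C_i)$ onto $(k', k' + 1)$, where
$$k' \equiv C_{i-1} + C_i + S - 1 - k \pmod{2S}.$$
So $k'$ and $k$ have the same parity, and $\tau$ permutes the $S$ unit intervals with even $k$. As $S$ is odd, one of these intervals, say $(k, k+1)$, lies on a cycle of odd length.

Suppose that an action realizes the given triple, and let $|p - (k + \frac12)\varepsilon| \leqslant \varepsilon / 4$. Apply to $\gamma(p)$ the elements $g_i$ prescribed by the cycle, following each by $g_0^{-1}$ when the image lies beyond $\gamma(2s)$. At each step the point is within $\varepsilon/4 + o(\varepsilon)$ of $\varepsilon$ times the center of the corresponding unit interval, so the defining formulas apply. Since the number of flips is odd, we obtain an element $g$ with $g \gamma(p) = \gamma(c - p)$ for all such $p$, where $c = (2k + 1)\varepsilon + o(\varepsilon)$. Then $g \neq 1$, and $g$ fixes $\gamma(c/2)$. So the action is not free.
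\end{proof}

\subsection{The example}
\label{subs:example}

We combine three rescaled copies of the action from Lemma \ref{le:AY}, so that over $\Q^n$ one of them must fall under Lemma \ref{le:odd}.

\begin{theorem}
\label{th:example}
There is a finitely presented $\R^2$-free group which is not $\Z^n$-free for any $n$.
\end{theorem}
\begin{proof}
Put $v_j = (1 - \alpha)^j (\alpha, \alpha^2, \alpha^3)$ for $j = 0, 1, 2$. Since $\alpha^4 = \alpha - \alpha^2 - \alpha^3$, we have $v_1 = A v_0$ and $v_2 = A v_1$, where
$$A(x, y, z) = (x - y,\ y - z,\ y + 2z - x).$$
By Lemma \ref{le:AY} and rescaling, each $v_j$ is realized by a free action of a surface group. In each of the three trees, mark the nine points $\gamma(c_i)$, $\gamma(c_i + s)$ for $0 \leqslant i \leqslant 3$, and $\gamma(4s)$. The gaps between consecutive marked points are
$$x + y, \quad z, \quad x, \quad y, \quad z, \quad x, \quad y + z, \quad s.$$
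By Lemma \ref{le:glue}, some finitely presented group $\Gamma$ has a free action on an $\R$-tree which realizes all three triples, with all marked points in one orbit $\Gamma x_0$. The distances between marked points are then values of the length function $l$ based at $x_0$.

Let $\cE$ consist of the following equations. For each $j$, express every distance between the nine marked points as the appropriate linear form in the third, fourth and fifth gaps, which are the entries of $v_j$. Add the equations $v_1 = A v_0$ and $v_2 = A v_1$. Let $G \supseteq \Gamma$ be the finitely presented $\R^2$-free group given by Lemma \ref{le:force}.

Suppose that $G$ is $\Z^n$-free. Then it acts freely on a $\Q^n$-tree. Take $x'$ as in Lemma \ref{le:force}, and replace each marked point $h x_0$ by $h x'$. By $\cE$, for each $j$ the nine new points lie on a segment, in the positions given by a triple $v_j'$. The entries of $v_j'$ are positive because the action is free, and $v_j' = A^j v_0'$. Whenever $g_i$ sends a marked point $h x_0$ to a marked point $h' x_0$, we have $g_i h = h'$, and so $g_i$ sends $h x'$ to $h' x'$. Therefore the new action realizes $v_0'$, $v_1'$ and $v_2'$.

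Looking at the last coordinate of $\Q^n$ in which $v_0'$ has a non-zero entry, write $v_0' = \varepsilon V + o(\varepsilon)$, where $\varepsilon > 0$ and $V \in \Z^3$ is primitive. Then $v_j' = \varepsilon A^j V + o(\varepsilon)$. Modulo $2$ we have
$$A(x,y,z) = (x + y,\ y + z,\ x + y), \qquad A^2(x,y,z) = (x+z,\ x+z,\ x+z).$$
So modulo $2$ we have $A^3 = 0$, and the only non-zero vector in the kernel of $A$ is $(1,1,1)$. Since $V \not\equiv 0 \pmod 2$, there is $j \in \{0, 1, 2\}$ such that all entries of $A^j V$ are odd. These entries are positive, because those of $v_j'$ are. This contradicts Lemma \ref{le:odd}.
\end{proof}

\end{document}
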